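\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\trop}{trop}

\begin{document}

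\title[Theta divisors in arbitrary characteristic]{Singularities of theta divisors in arbitrary characteristic via maximal degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Grushevsky and Salvati Manni conjectured that the complex principally polarized abelian varieties whose theta divisor is singular at an odd two-torsion point form a locus of codimension $g$ in $\calA_g$. We prove that this locus has pure codimension $g$ in every characteristic other than two. We also prove that the relative singular scheme of the universal theta divisor is flat and a local complete intersection over $\bZ$. It follows that every singular point of a theta divisor in positive characteristic lifts to characteristic zero.
\end{abstract}
\maketitle

\section{Introduction}

Since the work of Andreotti and Mayer \cite{am}, singularities of theta divisors have been a main source of special subvarieties of the moduli space $\calA_g$ of principally polarized abelian varieties (ppavs). Over $\bC$, the ppavs with singular theta divisor form a divisor $N_0$, studied by Beauville \cite{beauville}, Mumford \cite{mumford} and Debarre \cite{debarre}. A smaller locus $I_g$ consists of the ppavs whose symmetric theta divisor is singular at an odd two-torsion point, and so has multiplicity at least three there. By Casalaina-Martin--Friedman \cite{cmf} and Casalaina-Martin \cite{cm}, this condition singles out the closure of the locus of intermediate Jacobians of cubic threefolds among indecomposable ppavs of dimension five.

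On a finite cover of $\calA_g$, the locus $I_g$ is defined by $g$ equations: the vanishing of the gradient of an odd theta function. Grushevsky and Salvati Manni \cite[Conj.~1]{gsm} conjectured that its codimension is $g$. They showed that this would follow if, in every genus, each component met the boundary of Mumford's partial compactification. The conjecture is known for $g\le 5$ (see Grushevsky--Hulek \cite{gh1,gh2}), and it is the hypothesis under which the class of $I_g$ is computed in \cite[Thm.~1.1]{gh1}. All of this work is over $\bC$. The purpose of this paper is to determine the dimension of these loci over the integers.

We need some notation. Over $\bZ[1/2]$, let $\calA_g^-\to\calA_g$ be the finite \'etale cover parametrizing ppavs with an odd symmetric theta divisor $\Theta$. Let $\calI_g\subset \calA_g^-$ be the zero scheme of the differential at the origin of an equation of $\Theta$. Its image in $\calA_g$ is $I_g$.

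\begin{teo}\label{main1}
For every $g\ge 3$, the stack $\calI_g$ is flat and a local complete intersection over $\bZ[1/2]$, of pure relative dimension $g(g-1)/2$. In particular, in every characteristic other than two, each irreducible component of $I_g$ has codimension $g$ in $\calA_g$.
\end{teo}

The same method applies to arbitrary singular points, and then no characteristic has to be excluded. \'Etale locally on $\calA_g$ one can choose a relative theta divisor in the universal abelian scheme. Its relative singular scheme is locally defined by $g+1$ equations. Two choices differ by a unique translation, so these schemes glue to a stack $\calS_g$, proper over $\calA_g$.

\begin{teo}\label{main2}
For every $g\ge2$, the stack $\calS_g$ is flat and a local complete intersection over $\bZ$, of pure relative dimension $g(g+1)/2-1$.
\end{teo}

In particular, a ppav with a singular point on its theta divisor always lifts to characteristic zero together with the singular point, and $N_0$ is a divisor in every characteristic (Corollaries \ref{corlift} and \ref{coram}).

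Over $\bC$, the dimension statement in Theorem \ref{main2} is known: see Debarre \cite{debarre} and Ciliberto--van der Geer \cite{cvdg}, who build on Mumford \cite{mumford}. Those arguments use the heat equation to differentiate along subvarieties of $\calA_g$, and they depend on the characteristic being zero. Spreading out a complex statement leaves, for each $g$, an unspecified finite set of bad primes. The theorems above say that there are no bad primes for $\calS_g$, and no odd ones for $\calI_g$.

Our main tool is degeneration. It is difficult to control which degenerations a given subvariety $Z\subset\calA_g$ has, and the boundary strata are too numerous to be treated one at a time, as is done in \cite{gh2} for $g\le5$. We therefore take a deepest stratum met by the closure of $Z$, whatever it may be. Say it has torus rank $r$. The abelian parts of the limits then form a \emph{complete} subvariety of $\calA_{g-r}$. By a theorem of van der Geer \cite{vdg}, valid in all characteristics, this accounts for $g-r$ conditions. The other conditions come from the derivatives of the theta function along the torus. If the Fourier coefficients that vanish in the limit have indices spanning a space of dimension $u$, they impose $u$ conditions on the extension data. Cancellation among the remaining coefficients imposes the missing number of linear conditions on the valuations of the periods.

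The degeneration is constructed in Section \ref{secdeg}. The cancellation is analyzed in Section \ref{seclattice}, which is elementary. The theorems are proved in Section \ref{secproof}, and Section \ref{seccons} gives their consequences.

Two ideas are borrowed from tropical geometry. Measuring dimension by the rational rank of a valuation goes back to Bieri and Groves \cite{bg}. The flag of subspaces in Section \ref{seclattice} is modeled on the description of Bergman fans by Ardila and Klivans \cite{ak}, and on its use for singular hypersurfaces by Dickenstein, Feichtner and Sturmfels \cite{dfs}.

\subsection{Notations and Conventions}
Throughout, $k$ is an algebraically closed field of characteristic $p\ge0$, with prime field $\bF$. A \emph{theta divisor} is an effective divisor inducing the given principal polarization. For $p\neq2$, a symmetric theta divisor $\Theta$ is \emph{odd} if the isomorphism $[-1]^*\calO(\Theta)\cong\calO(\Theta)$ that is the identity at the origin acts by $-1$ on global sections. Equivalently, $\Theta$ has odd multiplicity at the origin.

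If $x$ is a point of an $F$-variety with values in an extension of $F$, then $\td_F(x)$ is the dimension of its Zariski closure over $F$. If $f$ is a function with values in a $\bQ$-vector space, then $\rk f$ is the dimension of the span of its values. In particular, for a bilinear or quadratic form, $\rk$ does \emph{not} denote the rank of its matrix.

\section{Degenerations of abelian varieties}\label{secdeg}

\subsection{The boundary of the moduli space}\label{secboundary}
Fix a level $l\ge3$ invertible in $k$. Write $\calA_{g,l}$ for the moduli scheme over $k$ of ppavs with a symplectic level $l$ structure.

\begin{teo}[van der Geer \cite{vdg}]\label{thmvdg}
In any characteristic, a complete subvariety of $\calA_{h,l}$ has dimension at most $h(h-1)/2$.
\end{teo}

Let $\overline{\calA}_{g,l}$ be a smooth projective toroidal compactification. We use the following facts from Faltings--Chai \cite[Thms.~IV.5.7, IV.6.7, V.5.8]{fc}. The universal abelian scheme extends to a semi-abelian scheme over $\overline{\calA}_{g,l}$. There are finitely many strata, and the closure of a stratum is a union of strata. Let $S$ be a stratum of torus rank $r>0$. Put $h=g-r$ and $X=\bZ^r$, and let $\calB\to\calA_{h,l}$ be the universal family.
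\begin{itemize}
\item[(1)] The morphism $S\to\Hom(X,\calB)$, which records the abelian part and the extension class, is affine. Indeed, it is the composite of a torus torsor and an isogeny.
\item[(2)] Over the complete local ring of $\overline{\calA}_{g,l}$ at a point of $S$, the family is given by Mumford's construction from data $(B,b,\tau)$. Here $B$ is a principally polarized abelian scheme and $b:X\to B$ is a homomorphism. The periods $\tau(m,n)$ trivialize, away from the boundary, the fibers of the Poincar\'e bundle at $(b(m),b(n))$.
\item[(3)] In this ring the ideal of $S$ is generated by elements $f_1,\dots,f_s$. After trivializing those fibers, some positive power of each $f_i$ is a unit times a Laurent monomial in the $\tau(m,n)$.
\end{itemize}

\subsection{Fourier expansions}\label{secfourier}
We will need valuations of higher rank, although convergence will always refer to a valuation of rank one.

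\begin{dfn}
A \emph{valued field} is an algebraically closed field $K\supset k$, complete for a nontrivial rank one valuation $v$, together with a valuation $w$ of the residue field $k_v$. Both $v$ and $w$ are assumed trivial on $k$.
\end{dfn}

We write $\nu$ for the composite valuation. Its ring $O_\nu\subset O_v$ is the preimage of $O_w\subset k_v$, and its residue field is denoted by $k_\nu$. Its value group $\Gamma$ is an ordered $\bQ$-vector space, and $v$ is the composite of $\nu$ with an order preserving map $\Gamma\to\bR$. If $L$ is a free $O_\nu$-module of rank one, then $\nu$ is also defined on $L\otimes K$. Note that a convergent series with a unique term of least $\nu$-value has nonzero sum.

Let $A$ be a ppav over $K$, with a theta divisor $\Theta$. We recall its uniformization (see \cite{bl}, \cite[Ch.~II, III]{fc} and \cite[\S\S3--4]{frss}). There is an extension
$$0\to T\to G\to B\to0$$
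over $O_v$, where $T$ is a torus with character group $X\cong\bZ^r$ and $B$ is a principally polarized abelian scheme. The space $A^{an}$ is the quotient of $G^{an}_K$ by a lattice, which the polarization identifies with $X$. The formal completion of $G$ is that of the semi-abelian model $\calG$ of $A$. The extension and the lattice are described by data $b$ and $\tau$ as in \S\ref{secboundary}, and $v\circ\tau$ is symmetric and positive definite.

For $n\in X$, the functions of weight $n$ on $G$ form a rigidified line bundle $\calO_n$ on $B$. The pull-back of $\calO(\Theta)$ to $G_K^{an}$ comes from a rigidified line bundle $M$ on $B$ inducing the polarization. We choose signs so that $M\otimes\calO_n\cong t_{b(n)}^*M$. An equation of $\Theta$ pulls back to an everywhere convergent series
$$\theta=\sum_{n\in X}\theta_n,\qquad 0\ne\theta_n\in H^0(B_K,M\otimes\calO_n).$$
Under the canonical isomorphisms of the theorem of the square, it satisfies
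\begin{equation}\label{eqfunctional}
\theta_{m+n}=\psi(m)\,\tau(m,n)\,t_{b(m)}^*\theta_n,
\end{equation}
where $\psi(m)$ is a nonzero element of the fiber of $M^{-1}$ at $b(m)$, independent of $n$. If $\Xi$ is the divisor of $\theta_0$, then the divisor of $\theta_n$ is $\Xi-b(n)$.

\begin{dfn}
We call $A$ \emph{admissible} if $B$ extends to an abelian scheme over $O_\nu$.
\end{dfn}

Assume that $A$ is admissible. By the valuative criterion, $b$, $M$ and the $\calO_n$ extend uniquely over $O_\nu$. Hence so do $G$ and the relative divisor $\Xi$. We write $B_0$, $b_0$ and $\Xi_0$ for the reductions to $k_\nu$. Each $H^0(B,M\otimes\calO_n)$ is free of rank one over $O_\nu$, so we may define
$$\beta(m,n)=\nu(\tau(m,n)),\qquad q(n)=\nu(\theta_n).$$
The form $\beta$ is symmetric, bilinear and independent of the choice of $\Theta$. The canonical isomorphisms in (\ref{eqfunctional}) are defined over $O_\nu$. Thus $q(m+n)=\nu(\psi(m))+\beta(m,n)+q(n)$, which gives
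\begin{equation}\label{eqq}
q(n)=q(0)+\mu(n)+\tfrac12\beta(n,n)
\end{equation}
for some homomorphism $\mu:X\to\Gamma$.

Since $B(K)=B(O_\nu)$, every $x\in G(K)$ can be written as $x=t\,x'$ with $t\in T(K)$ and $x'\in G(O_\nu)$. The homomorphism $\trop_x:X\to\Gamma$, $n\mapsto\nu(t^n)$, depends only on $x$.

\begin{lem}\label{lemcoef}
Let $x\in G(K)$ have image $z\in B(O_\nu)$, with reduction $z_0$. Trivialize $z^*M$ over $O_\nu$ and put $a_n=\theta_n(x)\in K$. Then:
\begin{itemize}
\item[i)] $\nu(a_n)\ge q(n)+\trop_x(n)$, with strict inequality if and only if $z_0+b_0(n)\in\Xi_0$;
\item[ii)] if $x$ maps to a singular point of $\Theta$, then $\sum a_n=0$ in $K$ and $\sum a_n n=0$ in $X\otimes K$.
\end{itemize}
\end{lem}
\begin{proof}
Write $\theta_n=c_n\sigma_n$, where $\sigma_n$ generates $H^0(B,M\otimes\calO_n)$ over $O_\nu$ and $\nu(c_n)=q(n)$. Then $a_n=c_nt^n\sigma_n(x')$. The last factor lies in $O_\nu$, and it is a non-unit exactly when $z_0\in\Xi_0-b_0(n)$. This proves i).

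The restriction of $\theta$ to the orbit $Tx$ is the Laurent series $\sum a_nt^n$. Under the hypothesis of ii), it vanishes at $t=1$ together with its first derivatives.
\end{proof}

\subsection{Maximal degenerations}
The next proposition bounds the dimension of a subvariety by the data of a single degeneration.

\begin{pro}\label{promax}
Let $Z\subset\calA_{g,l}$ be an irreducible closed subvariety which is not complete. Then there are a valued field $K$ and a $K$-point over the generic point of $Z$ with the following properties. The corresponding ppav is admissible, of some torus rank $r>0$. The ppav $B_0$, of dimension $h=g-r$, is defined over an algebraically closed subfield $F\subset k_\nu$, and
\begin{equation}\label{eqmax}
\dim Z\le\frac{h(h-1)}2+\td_F(b_0)+\rk\beta .
\end{equation}
Here $b_0$ is viewed as a point of $\Hom(X,B_0)\cong B_0^r$.
\end{pro}
\begin{proof}
Let $S$ be a stratum of least dimension meeting the closure $\overline Z$. It is a boundary stratum, and $\overline Z\cap S=\overline Z\cap\overline S$ is complete. Let $W$ be an irreducible component of this intersection. By (1), the map $W\to\Hom(X,\calB)$ is affine and proper, hence finite. The image $Y$ of $W$ in $\calA_{h,l}$ is complete, so $\dim Y\le h(h-1)/2$ by Theorem \ref{thmvdg}.

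Put $c=\dim Z-\dim W\ge1$ and $\kappa=k(W)$. Complete the local ring of $\overline Z$ at the generic point of $W$. Let $R$ be a quotient of this ring by a minimal prime, chosen so that $\dim R=c$. The generic point of $\operatorname{Spec}R$ lies over that of $Z$. The elements $f_i$ of (3) are nonzero in $R$, and the ideal they generate is primary to the maximal ideal. So the closed fiber of its blow-up is a subscheme of $\bP^{s-1}_\kappa$ of dimension $c-1$.

Choose a discrete valuation $v$ of the fraction field of $R$, centered at the generic point of a $(c-1)$-dimensional component of this fiber. We have $v(f_1)>0$. After renumbering, $f_2/f_1,\dots,f_c/f_1$ are units whose residues are algebraically independent over $\kappa$. Let $K$ be a completed algebraic closure of the fraction field. Choose a valuation $w$ of $k_v$ which is trivial on $\kappa$ and takes $\bQ$-linearly independent values on these $c-1$ residues.

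The ring $O_\nu$ dominates $R$. Hence, by (2), the ppav over $K$ is admissible, and $(B_0,b_0)$ is obtained by extension of scalars from the generic point of $W$. Let $F$ be the algebraic closure of $k(Y)$ in $k_\nu$. Then
$$\dim W=\dim Y+\td_F(b_0).$$
The values $\nu(f_1),\dots,\nu(f_c)$ are linearly independent. By (3) they lie in the span of the values of $\beta$, because units of $R$ have value zero. Thus $c\le\rk\beta$, and (\ref{eqmax}) follows.
\end{proof}

For Theorem \ref{main2} we also have to account for the dimension of the singular locus in a fiber.

\begin{lem}\label{lemfiber}
Let $A$ be an admissible ppav over a valued field $K$. Let $V\subset A$ be an irreducible closed subvariety of dimension $\delta$ containing the origin. Then there are an extension of valued fields $K'/K$, a point $x\in G(K')$ mapping to $V$, and an integer $0\le\delta_1\le\delta$ such that:
\begin{itemize}
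\item[i)] the reduction $z_0\in B_0(k_{\nu'})$ of the image of $x$ satisfies $\td_{k_\nu}(z_0)=\delta_1$;
\item[ii)] the values of $\trop_x$ span a subspace of $\Gamma'/\Gamma$ of dimension at least $\delta-\delta_1$.
\end{itemize}
\end{lem}
\begin{proof}
We use the following fact twice. Consider an integral scheme of finite type which is faithfully flat over a valuation ring. Then every component of the special fiber has the dimension of the generic fiber \cite[14.3.10]{ega}.

The closure of $V$ in the semi-abelian model $\calG$ over $O_v$ contains the zero section. Choose a valuation $v'$ of $K(V)$ extending $v$, centered at a generic point of the special fiber of this closure. Its residue field has transcendence degree $\delta$ over $k_v$, so $v'$ has rank one by Abhyankar's inequality. Let $K'$ be a completed algebraic closure of $K(V)$. The generic point of $V$ gives a point
$$x\in\calG(O_{v'})=G(O_{v'}),$$
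whose reduction $\bar x\in G(k_{v'})$ has $\td_{k_v}(\bar x)=\delta$. It remains to extend $w$ to $k_{v'}$.

Let $\bar z\in B(k_{v'})$ be the image of $\bar x$, and put $k_1=k_v(\bar z)$ and $\delta_1=\td_{k_v}(\bar z)$. The closure of $\bar z$ in $B_{O_w}$ has nonempty special fiber, by properness. Extend $w$ to a valuation $w_1$ of $k_1$ centered at a generic point of that fiber. This ensures i).

Choose $x_1\in G(O_{w_1})$ over $\bar z$, and write $\bar x=t\,x_1$ with $t\in T(k_{v'})$. Then $\td_{k_1}(t)=\delta-\delta_1$, so that many coordinates of $t$ are algebraically independent over $k_1$. Extend $w_1$ to a valuation $w'$ of $k_{v'}$ for which the values of these coordinates are linearly independent modulo the $\bQ$-span of the value group of $w_1$. For the resulting composite valuation we have $\trop_x(n)=w'(t^n)$. Inside $\Gamma'$, the value group of $w'$ meets $\Gamma$ in the value group of $w$. This gives ii).
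\end{proof}

\section{Cancellation in Fourier series}\label{seclattice}

In a series with sum zero, the least valuation occurs at least twice. For the series of Lemma \ref{lemcoef}, each such coincidence is a linear relation among the coefficients of a quadratic form. In this section we show that enough of these relations are independent.

Let $K$ be a valued field. We consider a subset $\Lambda\subset\bZ^d$ of one of two types:
\begin{itemize}
\item[(a)] $\Lambda=\{1\}\times\bZ^{d-1}$;
\item[(b)] $\Lambda=\varepsilon+2\bZ^d$ for some $\varepsilon\in\bZ^d$, where we assume $p\ne2$.
\end{itemize}
Let $\Lambda'$ be the group of differences of elements of $\Lambda$. Let $Q:\bZ^d\to\Gamma$ be a quadratic form whose composite with $\Gamma\to\bR$ is positive definite on $\Lambda'\otimes\bR$. Then $Q$ attains its minimum on every nonempty subset of $\Lambda$. Define
$$\calR=\operatorname{span}_\bQ\{\,n\otimes n-n'\otimes n'\ :\ n,n'\in\Lambda,\ Q(n)=Q(n')\,\}.$$
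We view $Q$ as the linear map on symmetric tensors which sends $n\otimes n$ to $Q(n)$. It vanishes on $\calR$, and $\rk Q$ is the dimension of its image.

\begin{pro}\label{prolattice}
Let $(a_n)_{n\in\Lambda}$ be elements of $K$ with $\nu(a_n)\ge Q(n)$ and
$$\sum_{n\in\Lambda}a_n n=0\quad\text{in }K^d.$$
In case (b), assume also that $a_{-n}=-a_n$. Let $u$ be the dimension of the $\bQ$-span of $\Lambda_0=\{n\in\Lambda:\nu(a_n)>Q(n)\}$. Then $\dim\calR\ge d-u$.
\end{pro}
\begin{proof}
A bar denotes the image of an integral vector or tensor after tensoring with $\bF$. In both cases $\bar\Lambda$ spans $\bF^d$.

We first construct a flag in $\bF^d$. Let $U_0$ be the span of $\bar\Lambda_0$, so that $\dim U_0\le u$. As long as $U_{j-1}\ne\bF^d$, put
$$\gamma_j=\min\{Q(n):n\in\Lambda,\ \bar n\notin U_{j-1}\},\qquad
\Lambda_j=\{n\in\Lambda:\bar n\notin U_{j-1},\ Q(n)=\gamma_j\},$$
and let $U_j$ be the span of $U_{j-1}$ and $\bar\Lambda_j$. Choose $E_j\subset\Lambda_j$ mapping bijectively to a basis of $U_j/U_{j-1}$. Together with a basis of $U_0$, the sets $\bar E_j$ form a basis of $\bF^d$. We use it to write tensors as matrices.

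Let $\bar\calR$ be the $\bF$-span of the images of the integral tensors in $\calR$. Then $\dim_\bF\bar\calR\le\dim_\bQ\calR$. Since $\sum_j|E_j|=d-\dim U_0$, it suffices to show that, for each $j$, the image of $\bar\calR\cap U_j^{\otimes2}$ in $U_j^{\otimes2}/U_{j-1}^{\otimes2}$ has dimension at least $|E_j|$.

Fix $j$. The tensors $\bar e\otimes\bar e-\bar e'\otimes\bar e'$ with $e,e'\in E_j$ give $|E_j|-1$ dimensions. These tensors, and all elements of $U_{j-1}^{\otimes2}$, satisfy the following linear condition:
\begin{itemize}
\item[$(*)$] in the rows indexed by $E_j$, all off-diagonal entries vanish, and the diagonal entries have sum zero.
\end{itemize}
So it is enough to find one element of $\bar\calR\cap U_j^{\otimes2}$ which violates $(*)$.

Fix $e\in E_j$, and let $\xi:\bF^d\to\bF$ be the coordinate function of $\bar e$. We have $\sum a_n\xi(\bar n)=0$. If $\xi(\bar n)\ne0$, then $\bar n\notin U_{j-1}$, and in particular $n\notin\Lambda_0$. The corresponding term therefore has value $Q(n)\ge\gamma_j$. The term of $e$ has value $\gamma_j$. In case (b), the terms of $e$ and $-e$ add up to $2a_e$, which again has value $\gamma_j$. Since the whole sum vanishes, there is an element
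$$n\in\Lambda_j\quad\text{with}\quad n\ne\pm e\quad\text{and}\quad\xi(\bar n)\ne0 .$$

Put $\rho=n\otimes n-e\otimes e\in\calR$, so that $\bar\rho\in U_j^{\otimes2}$. If $\bar\rho$ violates $(*)$, we are done. Suppose that it satisfies $(*)$. The row of $e$ shows that $\bar n=\alpha\bar e$ for some $\alpha\in\bF$, and the diagonal shows that $\alpha^2=1$. In case (a), comparing first coordinates gives $\alpha=1$. In case (b), we may replace $n$ by $-n$ to arrange $\alpha=1$. Thus $\bar n=\bar e$ although $n\ne e$. This forces $p>0$, and in both cases
$$n=e+pm\quad\text{with}\quad 0\ne m\in\Lambda'.$$

Consider $y=e+m\in\Lambda$. From $Q(e+pm)=Q(e)$ we obtain
$$Q(y)=Q(e)-(p-1)Q(m)<\gamma_j,$$
and hence $\bar y\in U_{j-1}$. The tensor
$$\rho/p=e\otimes m+m\otimes e+p\,m\otimes m$$
is integral and lies in $\calR$. Its image is
$$\bar e\otimes\bar y+\bar y\otimes\bar e-2\,\bar e\otimes\bar e\ \in\ U_j^{\otimes2}.$$
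If $p$ is odd, this violates the condition on the diagonal in $(*)$. If $p=2$, we are in case (a), so $\bar y\ne0$. The row of $e$ then has a nonzero off-diagonal entry, and $(*)$ fails again.
\end{proof}

The loss of $u$ relations will be compensated by the following observation.

\begin{lem}\label{lemext}
Let $B$ be an abelian variety of dimension $h$ over an algebraically closed field $F$, and let $D\subsetneq B$ be closed. Let $\phi:\bZ^d\to B(F')$ be a homomorphism, where $F'/F$ is a field extension. If $\phi$ maps $u$ linearly independent vectors into $D$, then $\td_F(\phi)\le dh-u$.
\end{lem}
\begin{proof}
Evaluation at these vectors is a surjective homomorphism $B^d\to B^u$. The point $\phi$ lies in the preimage of $D^u$, which has codimension at least $u$.
\end{proof}

\section{The dimension of the singular loci}\label{secproof}

Suppose that a closed subscheme of a smooth scheme over $\bZ$ is locally defined by $c$ equations, and that all its fibers have codimension at least $c$. Then it is flat and a local complete intersection, of pure relative codimension $c$ \cite[11.3.8]{ega}. So for both theorems it is enough to bound the dimension over each field $k$, and we may do this after adding a level structure. Products of ppavs show that $\calI_g$ and $\calS_g$ are nonempty for $g\ge3$ and $g\ge2$ respectively.

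\subsection{Proof of Theorem \ref{main1}}
Assume $p\ne2$, and let $Z$ be an irreducible component of the preimage of $I_g$ in $\calA_{g,l}$. We must show that $\dim Z\le g(g-1)/2$. If $Z$ is complete, this is Theorem \ref{thmvdg}. Otherwise, let $A$ over $K$ be given by Proposition \ref{promax}. It has an odd symmetric theta divisor $\Theta$ which is singular at the origin. We expand its equation as in \S\ref{secfourier}.

We first express the symmetry of $\Theta$ in terms of the $\theta_n$. The normalized isomorphism $[-1]^*\calO(\Theta)\cong\calO(\Theta)$ pulls back to an isomorphism between the pull-backs of $[-1]^*M$ and $M$ to $G_K^{an}$. An invertible analytic function on $T_K^{an}$ is a constant times a character, and $B$ is connected. So this isomorphism has a single weight, say $-\varepsilon\in X$. In other words, it comes from an isomorphism of rigidified line bundles
$$\varphi:[-1]^*M\longrightarrow M\otimes\calO_{-\varepsilon}$$
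on $B_K$. Since the Picard scheme is separated, $\varphi$ extends to an isomorphism over $O_\nu$. The oddness of $\Theta$ means that
\begin{equation}\label{eqodd}
\varphi([-1]^*\theta_n)=-\theta_{-n-\varepsilon}\qquad(n\in X).
\end{equation}

Taking valuations in (\ref{eqodd}) gives $q(-n-\varepsilon)=q(n)$. By (\ref{eqq}), this implies $\mu(n)=\frac12\beta(n,\varepsilon)$. After rescaling $\theta$, we therefore have
$$q(n)=Q(2n+\varepsilon),\qquad\text{where }Q(m)=\tfrac18\beta(m,m).$$
Taking divisors in (\ref{eqodd}) for $n=0$ gives $-\Xi_0=\Xi_0+b_0(\varepsilon)$. Choose $c_0\in B_0(k_\nu)$ with $2c_0=b_0(\varepsilon)$. Then $\Xi_0+c_0$ is one of the finitely many symmetric theta divisors of $B_0$, so it is defined over $F$. Let $D\subsetneq B_0$ be its image under multiplication by two. (If $h=0$, both are empty.)

Now apply Lemma \ref{lemcoef} at the identity of $G$, and index the coefficients by $m=2n+\varepsilon\in\Lambda=\varepsilon+2X$. We obtain $\nu(a_m)\ge Q(m)$ and $\sum a_mm=0$, while (\ref{eqodd}) gives $a_{-m}=-a_m$. Proposition \ref{prolattice}, in case (b) with $d=r$, yields
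$$\rk\beta=\rk Q\le\frac{r(r+1)}2-(r-u).$$
If $m=2n+\varepsilon$ lies in $\Lambda_0$, then $b_0(n)\in\Xi_0$, and so $b_0(m)=2(b_0(n)+c_0)\in D$. Lemma \ref{lemext} gives
$$\td_F(b_0)\le rh-u .$$
Substituting both bounds into (\ref{eqmax}), we find
$$\dim Z\le\frac{h(h-1)}2+rh+\frac{r(r-1)}2=\frac{g(g-1)}2 .$$
This proves Theorem \ref{main1}.\qed

\subsection{Proof of Theorem \ref{main2}}
Now $p$ is arbitrary. Let $Z\subset\calA_{g,l}$ be an irreducible closed subvariety. Suppose that, at its geometric generic point, $\Sing\Theta$ has dimension $\delta\ge0$. We must show that
\begin{equation}\label{eqgoal}
\dim Z+\delta\le\frac{g(g+1)}2-1 .
\end{equation}
If $Z$ is complete, this follows from Theorem \ref{thmvdg} and $\delta\le g-1$. Otherwise, let $A$ over $K$ be given by Proposition \ref{promax}. Translate $\Theta$ so that a $\delta$-dimensional component $V$ of $\Sing\Theta$ contains the origin, and scale $\theta$ so that $q(0)=0$. Let $K'$, $x$ and $\delta_1$ be given by Lemma \ref{lemfiber}.

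Choose $c_0\in B_0(k_\nu)$ so that $D=\Xi_0+c_0$ is defined over $F$. On $\bZ\oplus X$, define a quadratic form and a homomorphism by
\begin{align*}
Q(n_0,n)&=\tfrac12\beta(n,n)+n_0\bigl(\mu(n)+\trop_x(n)\bigr),\\
\phi(n_0,n)&=n_0(z_0+c_0)+b_0(n).
\end{align*}
The forms $\beta$ and $\mu$ take values in $\Gamma$, and the points $b_0$ and $c_0$ are defined over $k_\nu$. Thus Lemma \ref{lemfiber} gives
$$\rk Q\ge\rk\beta+\delta-\delta_1,\qquad\td_F(\phi)\ge\td_F(b_0)+\delta_1 .$$
Together with (\ref{eqmax}), this shows that
\begin{equation}\label{eqmax2}
\dim Z+\delta\le\frac{h(h-1)}2+\td_F(\phi)+\rk Q .
\end{equation}

By Lemma \ref{lemcoef}, the coefficients $a_n=\theta_n(x)$ satisfy $\nu'(a_n)\ge Q(1,n)$ and $\sum a_n\,(1,n)=0$. The inequality is strict exactly when $\phi(1,n)\in D$. Proposition \ref{prolattice}, in case (a) with $d=r+1$, gives $\dim\calR\ge r+1-u$.

The form $Q$ also vanishes on the tensor $(1,0)\otimes(1,0)$. This tensor is not in $\calR$, because in the standard basis every element of $\calR$ has first diagonal entry zero. Hence
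$$\rk Q\le\frac{(r+1)(r+2)}2-(r+1-u)-1=\frac{r(r+1)}2+u-1 .$$
Lemma \ref{lemext} gives $\td_F(\phi)\le(r+1)h-u$. So the right hand side of (\ref{eqmax2}) is at most
$$\frac{h(h+1)}2+rh+\frac{r(r+1)}2-1=\frac{g(g+1)}2-1 .$$
This proves (\ref{eqgoal}), and with it Theorem \ref{main2}.\qed

\begin{rem}
Two related statements are not proved here. The conjecture is restated in \cite{gh1} with the added assertion that $I_g$ is reduced, and \cite[Conj.~1]{gsm} also predicts codimension $g$ for the locus of ppavs with an arbitrary triple point. Theorem \ref{main1} does show that the fibers of $\calI_g$ are Cohen--Macaulay, so their reducedness can be checked at generic points.
\end{rem}

\section{Relations to the loci in characteristic zero}\label{seccons}

\subsection{Lifting singular points}
Flatness has the following concrete meaning.

\begin{cor}\label{corlift}
Let $(A,\Theta)$ be a ppav over an algebraically closed field $k$ of characteristic $p>0$, and let $x\in\Sing\Theta$. Then $(A,\Theta,x)$ lifts to a discrete valuation ring of characteristic zero, finite over the Witt ring $W(k)$, in such a way that $x$ remains a singular point. If $p\ne2$, $\Theta$ is odd and $x$ is the origin, then the lift can be chosen with $\Theta$ odd and $x$ the origin.
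\end{cor}
\begin{proof}
Take an \'etale chart of $\calS_g$, respectively $\calI_g$, over $W(k)$, and consider its complete local ring at the given point. It is flat over $W(k)$, so $p$ is part of a system of parameters. The quotient by the other parameters is finite over $W(k)$ and has dimension one. The normalization of a one-dimensional component of this quotient gives the required ring.
\end{proof}

Let $N_j\subset\calA_g$ be the Andreotti--Mayer locus, where $\dim\Sing\Theta\ge j$.

\begin{cor}\label{coram}
Let $g\ge2$. In every characteristic, $N_0$ is a divisor, and it is the reduction of the corresponding divisor in characteristic zero. Moreover, every component of $N_j$ has codimension at least $j+1$.
\end{cor}
\begin{proof}
The last assertion is (\ref{eqgoal}). Since $\calS_g$ is flat over $\bZ$ and proper over $\calA_g$, its image $N_0$ is the closure of $N_0\otimes\bQ$. The latter is a divisor \cite{beauville,mumford}. Its closure in the smooth $\bZ$-stack $\calA_g$ is a relative divisor.
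\end{proof}

\subsection{The class of the gradient locus}
Let $\lambda_i$ be the Chern classes of the Hodge bundle $\mathbb E$. The formula of Grushevsky and Hulek \cite[Thm.~1.1]{gh1} now holds with no hypothesis on the codimension.

\begin{cor}
For $g\ge 3$ and $p\ne2$, the push-forward of the fundamental cycle of $\calI_g\otimes k$ to $CH^g(\calA_g\otimes k)_\bQ$ is
$$2^{g-1}(2^g-1)\sum_{i=0}^g\lambda_{g-i}\left(\frac{\lambda_1}2\right)^i .$$
\end{cor}
\begin{proof}
We argue as in \cite{gh1}. By Theorem \ref{main1}, $\calI_g\otimes k$ is the zero scheme of a regular section of $\mathbb E\otimes0^*\calO(\Theta)$, so its class is the top Chern class of this bundle. The line bundle $0^*\calO(\Theta)$ has rational class $\lambda_1/2$ by \cite[Thm.~I.5.1]{fc}. Finally, $\calA_g^-\to\calA_g$ has degree $2^{g-1}(2^g-1)$.
\end{proof}

\subsection{Intermediate Jacobians}
Let $\theta^{(g)}_{\rm null}\subset\calA_g$ be the locus of ppavs with a vanishing even theta constant. Over $\bC$, the locus $I_3$ consists of the products of three elliptic curves, and
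$$I_4=\calA_1\times\theta^{(3)}_{\rm null},\qquad I_5=IJ\cup\bigl(\calA_1\times\theta^{(4)}_{\rm null}\bigr),$$
where $IJ$ is the closure of the locus of intermediate Jacobians of cubic threefolds (see \cite{cmf,cm} and \cite[\S2]{gh1}).

\begin{cor}
The same descriptions hold set-theoretically in every odd characteristic, with $IJ$ replaced by its reduction. In particular, an indecomposable principally polarized fivefold in odd characteristic lies in $I_5$ if and only if it is a specialization of intermediate Jacobians of smooth cubic threefolds in characteristic zero.
\end{cor}
\begin{proof}
By Theorem \ref{main1}, the locus $I_g$ over $\bZ[1/2]$ is the closure of its generic fiber. The product loci above are closed over $\bZ[1/2]$, because the product morphisms are proper. They are contained in $I_g$, because multiplicities of theta divisors add in products. Taking closures of the descriptions in characteristic zero gives the result.
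\end{proof}

\begin{thebibliography}{99}

\bibitem{am} A. Andreotti and A. L. Mayer, \emph{On period relations for abelian integrals on algebraic curves}, Ann. Scuola Norm. Sup. Pisa (3) \textbf{21} (1967).

\bibitem{ak} F. Ardila and C. J. Klivans, \emph{The Bergman complex of a matroid and phylogenetic trees}, J. Combin. Theory Ser. B \textbf{96} (2006).

\bibitem{beauville} A. Beauville, \emph{Prym varieties and the Schottky problem}, Invent. Math. \textbf{41} (1977).

\bibitem{bg} R. Bieri and J. R. J. Groves, \emph{The geometry of the set of characters induced by valuations}, J. Reine Angew. Math. \textbf{347} (1984).

\bibitem{bl} S. Bosch and W. L\"utkebohmert, \emph{Degenerating abelian varieties}, Topology \textbf{30} (1991).

\bibitem{cm} S. Casalaina-Martin, \emph{Cubic threefolds and abelian varieties of dimension five. II}, Math. Z. \textbf{260} (2008).

\bibitem{cmf} S. Casalaina-Martin and R. Friedman, \emph{Cubic threefolds and abelian varieties of dimension five}, J. Algebraic Geom. \textbf{14} (2005).

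\bibitem{cvdg} C. Ciliberto and G. van der Geer, \emph{The moduli space of abelian varieties and the singularities of the theta divisor}, Surv. Differ. Geom. VII, Int. Press, 2000; arXiv:math/9911127.

\bibitem{debarre} O. Debarre, \emph{Le lieu des vari\'et\'es ab\'eliennes dont le diviseur th\^eta est singulier a deux composantes}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{25} (1992).

\bibitem{dfs} A. Dickenstein, E. M. Feichtner, and B. Sturmfels, \emph{Tropical discriminants}, J. Amer. Math. Soc. \textbf{20} (2007).

\bibitem{fc} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Ergeb. Math. Grenzgeb. (3), vol.~22, Springer, 1990.

\bibitem{frss} T. Foster, J. Rabinoff, F. Shokrieh, and A. Soto, \emph{Non-Archimedean and tropical theta functions}, Math. Ann. \textbf{372} (2018); arXiv:1705.08212.

\bibitem{vdg} G. van der Geer, \emph{Cycles on the moduli space of abelian varieties}, Moduli of curves and abelian varieties, Aspects Math. E33, Vieweg, 1999.

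\bibitem{ega} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).

\bibitem{gh1} S. Grushevsky and K. Hulek, \emph{The class of the locus of intermediate Jacobians of cubic threefolds}, Invent. Math. \textbf{190} (2012); arXiv:1103.1857.

\bibitem{gh2} S. Grushevsky and K. Hulek, \emph{Principally polarized semi-abelic varieties of small torus rank, and the Andreotti--Mayer loci}, Pure Appl. Math. Q. \textbf{7} (2011); arXiv:1103.1858.

\bibitem{gsm} S. Grushevsky and R. Salvati Manni, \emph{The loci of abelian varieties with points of high multiplicity on the theta divisor}, Geom. Dedicata \textbf{139} (2009); arXiv:0805.4148.

\bibitem{mumford} D. Mumford, \emph{On the Kodaira dimension of the Siegel modular variety}, Algebraic geometry: open problems (Ravello, 1982), Lecture Notes in Math., vol.~997, Springer, 1983.

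\end{thebibliography}

\end{document}
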